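\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.8cm]{geometry}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Diff{\mathrm{Diff}}
\def\id{\mathrm{id}}
\def\cC{\mathcal C}
\def\cT{\mathcal T}
\def\cB{\mathcal B}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{problem}[prop]{Problem}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Coverings of jets and robustly dense groups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed connected manifold. We show that generating a $C^\infty$-dense subgroup of $\Diff^\infty_0(M)$ is an open property, and that it holds on a non-empty open set of pairs of diffeomorphisms. The proof uses a covering property, similar to that of parablenders, for the jets at all points of $M$ at once. We also prove Berger's conjecture that any countable set of smooth circle diffeomorphisms is contained in the semi-groups spanned by a locally dense set of tuples, and its counterpart for groups in every dimension.
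\end{abstract}

\section{Introduction}

\subsection{Looking for dense groups of diffeomorphisms}

Which transformations can be approximated by composing finitely many given ones? For Lie groups the answer goes back to Zassenhaus and Kuranishi.

\begin{thm}[see \cite{Ku51,BG03}]
A connected semisimple Lie group has a neighborhood of the identity in which any elements whose logarithms generate the Lie algebra generate a dense subgroup.
\end{thm}

In such a group, density survives any small perturbation of the generators.

For diffeomorphisms, Ghys \cite{Gh93} showed that the iterated commutators of analytic maps close to the identity converge to the identity. Nakai \cite{Na94} and Loray--Rebelo \cite{LR03} found local flows in the closure of holomorphic pseudo-groups. A second line of work starts from the blenders of Bonatti--D\'iaz \cite{BD96}. It gives robustly minimal actions with two generators \cite{HN14} and stably ergodic actions \cite{FNR21}. A third one concerns universal dynamics, which approximate any map after restriction to a small domain and rescaling. See \cite{Tu15,MT26} for diffeomorphisms and \cite{AST17} for locally generic semi-groups of the interval.

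These results describe orbits, or the restrictions of group elements to small sets. They do not approximate a given diffeomorphism on the whole manifold. In this direction, Berger \cite{Be21} obtained a locally dense set of tuples of circle diffeomorphisms whose semi-group contains a smooth conjugate of a rotation. He then proposed:

\begin{conj}[Berger {\cite[Introduction]{Be21}}]\label{conjB}
For some finite alphabet $\mathcal A$ the following holds. Given any countable set $C\subset \Diff^\infty(\R/\Z)$, the tuples in $\Diff^\infty(\R/\Z)^{\mathcal A}$ whose semi-group contains $C$ form a set whose $C^r$-closure has non-empty interior, for every $2\le r\le \infty$.
\end{conj}

He noted that dense semi-groups would then be locally Baire generic, and he expected a generalization to higher dimensions. The case of Lie groups suggests asking for more than genericity:

\begin{problem}\label{pb}
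Given a closed connected manifold $M$, is there a non-empty open set of tuples of diffeomorphisms, \emph{each} of which generates a dense subgroup of $\Diff_0^\infty(M)$?
\end{problem}

The \emph{main result} of this paper answers Problem \ref{pb} positively, on every such manifold and with two generators. In fact every dense finitely generated subgroup is robustly dense. We also prove Conjecture \ref{conjB}, including the case $r=1$. The statements are in section \ref{secstat}.

\subsection{Parablenders and groups}

Our argument has a parallel in the parablender of \cite{Be16,BCP17}, in the form used in \cite{Be17}. There, a bounded open set of jets is covered by finitely many pieces, and each piece is sent back into the set by an inverse branch of the dynamics. This is an open condition. Iterating it gives an itinerary which matches any prescribed jet with unlimited precision. The configuration is then replicated, so as to act near all parameters at once.

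We consider the jets of a diffeomorphism at all points of $M$. The role of the inverse branch is played by the following operation: compose with an element of the group, then look at $M$ with a higher magnification. The difficulty is that $\Diff^\infty_0(M)$ is not locally compact, so the number of branches needed grows with the magnification. The group has to produce these branches by itself. We show that it does: \emph{a covering at one scale replicates at the next scale}.

Two classical ideas enter the replication. Refining a net by commutators is the principle of the Solovay--Kitaev algorithm \cite{DN06}. Reaching high Fourier modes by brackets of low ones is familiar in control theory \cite{AS05}.

\section{Statement of the main Theorem}

\subsection{Norms on jets}

Let $M$ be a closed connected manifold of dimension $d\ge1$, with a Riemannian metric $g$. Let $G=\Diff_0^\infty(M)$ be the identity component of its diffeomorphism group, with the $C^\infty$-topology. All vector fields are smooth. If $\phi\in G$ moves every point by less than the injectivity radius, its \emph{displacement} is the small vector field $u_\phi$ defined by
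\[\phi(x)=\exp_x u_\phi(x)\;.\]
Whenever we write $u_\phi$, this condition is understood.

We shall raise the order of the jets continuously. For a real \emph{order} $r\ge1$, put $R=\lfloor r\rfloor$ and
\[w_j=1\quad (j\le R),\qquad w_{R+1}=r-R,\qquad w_j=0\quad (j>R+1)\;.\]
Given a \emph{scale} $\lambda\ge1$ and a \emph{radius} $s>0$, the norm of a vector field $X$ is
\[|X|_{\lambda,s,r}:=\sup_{x\in M}\sum_{j\ge0} w_j\frac{s^j}{j!}\,\lambda^{1-j}|\nabla^jX(x)|\;,\]
where $|\nabla^jX(x)|$ is the operator norm of a $j$-linear map. The factor $\lambda^{1-j}$ means that $X$ is measured with the magnified metric $\lambda^2g$. Notice that
\begin{equation}\label{scale}
|X|_{L\lambda,s,r}=L\,|X|_{\lambda,s/L,r}\;.
\end{equation}

\subsection{Coverings involved}

Put $b:=18d$. The \emph{targets} at scale $\lambda$ and order $r$ are the elements of
\[\cT(\lambda,r):=\{X:\ \lambda^{1-j}|\nabla^jX|\le b^j \text{ on } M\text{, for all integers } 0\le j\le r+2\}\;.\]
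By the Arzel\`a--Ascoli Theorem, this set is totally bounded for the $C^{R+1}$-norm.

\begin{defi}[Covering]
A subgroup $\Gamma\subset G$ satisfies the \emph{covering property} $\cC(\lambda,\epsilon,\theta,r)$ if for every $X\in\cT(\lambda,r)$ there exists $\gamma\in\Gamma$ such that
\[|u_\gamma-\epsilon X|_{\lambda,1,r}\le\theta\epsilon\;.\]
We call $\epsilon$ the \emph{amplitude} and $\theta$ the \emph{relative error}.
\end{defi}

\subsection{Statement of the main Theorem}\label{secstat}

\begin{theo}[Main theorem]\label{main}
There exist an integer $R_*$ and finitely many non-empty $C^{R_*}$-open subsets $O_1,\dots,O_q$ of $G$ such that every subgroup of $G$ which meets all of them is $C^\infty$-dense in $G$.
\end{theo}

Meeting the sets $O_i$ will ensure one covering property, at one scale. Nothing is assumed on the size of the derivatives of order greater than $R_*$.

\begin{coro}\label{corB}
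For every $m\ge2$, the tuples which generate a $C^\infty$-dense subgroup of $G$ form a non-empty $C^{R_*}$-open subset of $G^m$. Its $C^\infty$-closure contains $(\id,\dots,\id)$.
\end{coro}

As $G$ is not abelian, one generator is never enough. The first item of the next theorem proves Conjecture \ref{conjB}.

\begin{theo}\label{thC}
\begin{enumerate}[$(1)$]
\item There exist a finite set $\mathcal A$ and a non-empty $C^1$-open set $\mathcal U\subset\Diff^\infty(\R/\Z)^{\mathcal A}$ such that, for every countable $C\subset\Diff^\infty(\R/\Z)$, the tuples whose semi-group contains $C$ are $C^\infty$-dense in $\mathcal U$.
\item For every $M$, there exist $m$ and a non-empty open set $\mathcal U\subset G^m$ such that, for every countable $C\subset G$, the tuples whose group contains $C$ are $C^\infty$-dense in $\mathcal U$.
\end{enumerate}
\end{theo}

Item (2) relies on the main theorem. Item (1) uses a simpler covering, special to the circle, together with the Herman--Yoccoz Theorem. Both use an embedding theorem of Le Roux--Mann.

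\begin{rema}
The proof of Theorem \ref{main} needs exact inverses, and it gives a large $R_*$. We do not know whether Theorem \ref{main} holds for semi-groups, nor the least possible $R_*$.
\end{rema}

\section{Sketch of proof}\label{sketch}

Put $L:=32$. We write $|X|_s$ for $|X|_{\lambda,s,r}$ when the scale and the order are clear.

The order in which the parameters are chosen is essential. A statement holds \emph{in the limit regime} if
\begin{itemize}
\item there is $\eta_0>0$,
\item for every $\eta\in(0,\eta_0]$ there is $R_0$,
\item for every integer $R\ge R_0$ there is $\lambda_0$,
\end{itemize}
such that it holds for all $r\in[R,R+1)$, $\lambda\ge\lambda_0$ and $\epsilon\in(0,\eta]$. The thresholds may depend on the constants fixed beforehand. They do not depend on the group, the fields or the diffeomorphisms considered. We write $o(1)$ for a quantity which is smaller than any given positive number in the limit regime. Constants denoted by $C$ or $K$ never depend on $\eta,\epsilon,r,\lambda$. The constant in $O(1/\lambda)$ may depend on $R$.

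The first proposition compares the group with its Lie algebra. A commutator usually loses one derivative. Here it only loses some radius, as it would for analytic maps, because lowering the radius damps the top derivatives by a factor exponentially small in $R$.

\begin{prop}\label{calc}
Let $0<s'<s\le1$ and $K\ge1$. There is $C$ such that, in the limit regime:
\begin{enumerate}[$(a)$]
\item For any number $N$ of factors, if $\sum_{i=1}^N|u_{\phi_i}|_s\le K\epsilon$, then
\[\Big|u_{\phi_N\circ\cdots\circ\phi_1}-\sum_iu_{\phi_i}\Big|_{s'}\le\epsilon\, o(1)\;.\]
\item Let $A,B$ be fields with $|A|_s,|B|_s,|[A,B]|_s\le K$. Let $\vartheta\le K$ and let $\psi,\phi\in G$ satisfy
\[|u_\psi-\eta A|_s\le\vartheta\eta\quad\text{and}\quad|u_\phi-\epsilon B|_s\le\vartheta\epsilon\;.\]
Assume that either $\epsilon\ge\eta^K$, or $r$ is an integer and $|u_\psi|_{\lambda,s,r+1}\le K\eta$. Then the commutator $c=\phi^{-1}\psi^{-1}\phi\psi$ satisfies
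\[|u_c-\eta\epsilon[A,B]|_{s'}\le\eta\epsilon\,(C\vartheta+o(1))\;.\]
\end{enumerate}
\end{prop}

This will be proved in section \ref{seccalc}. The two cases of $(b)$ lead to the following hypothesis on a subgroup $\Gamma$, where $\theta\in(0,1]$:
\begin{itemize}
\item[$(H)$] $\Gamma$ satisfies $\cC(\lambda,\epsilon,\theta,r)$. Moreover either $\epsilon=\eta$, or $r$ is an integer and $\Gamma$ satisfies $\cC(\lambda,\eta,\theta,r+1)$.
\end{itemize}

Brackets add frequencies. Hence iterated commutators approximate fields which oscillate much faster than the targets.

\begin{prop}\label{freq}
There are $C_1\ge1$ and, for every $\beta>0$, a number $\theta_\beta\in(0,1]$, such that in the limit regime $(H)$ implies:
\begin{enumerate}[$(i)$]
\item For all $X\in\cT(L\lambda,r)$ and $t\in[0,1]$, there is $\gamma\in\Gamma$ with
\[|u_\gamma-t\epsilon X|_{1/2}\le\epsilon\,(C_1\theta t+o(1))\;.\]
\item If $\theta\le\theta_\beta$, $\delta\in[0,1]$ and $Z$ is any field with $|Z|_{1/2}\le\delta\epsilon$, there is $\gamma\in\Gamma$ with
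\[|u_\gamma-Z|_{1/16}\le\epsilon\,(\beta\delta+o(1))\;.\]
\end{enumerate}
\end{prop}

This will be proved in section \ref{secfreq}. Item $(i)$ reaches the targets of the next scale, but it multiplies the relative error by a constant. This error is still regular at the old scale, so item $(ii)$ removes most of it. This gives the replication.

\begin{prop}\label{repl}
There is $\theta_0\in(0,1]$ such that for all $\theta\in(0,\theta_0]$ and $t\in(0,1]$, in the limit regime, $(H)$ implies $\cC(L\lambda,t\epsilon,\theta/4,r)$.
\end{prop}

By iterating the replication, all the parameters of the covering can be improved.

\begin{prop}\label{boot}
There exist an arbitrarily small $\eta_*>0$, an integer $R_*$ and a scale $\lambda_*$ with the following property. Let $\Gamma$ satisfy $\cC(\lambda_*,\eta_*,\theta_0,R_*)$. Then for every $\theta>0$, for every large $i$, for every large integer $R$, the property $\cC(L^j\lambda_*,2^{-i}\eta_*,\theta,R)$ holds for every large $j$.
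\end{prop}

These two propositions will be proved in section \ref{secrepl}. In section \ref{secmain} we deduce the main theorem from them, by following an itinerary as for a blender.

\section{Products and commutators (proof of Prop. \ref{calc})}\label{seccalc}

\paragraph{Euclidean inequalities.} Let $u$ be a smooth map from an open subset of $\R^d$ to a normed space. Its \emph{majorant} at $x$ is the polynomial $s\mapsto\sum_jw_js^j|D^ju(x)|/j!$. We denote by $\|u\|_{s,r}$, or $\|u\|_s$, the supremum over $x$ of its value at $s$.

\begin{lemm}
For $0<s'<s$, the following holds at every order:
\begin{enumerate}[$(E_1)$]
\item $\|u\cdot v\|_s\le\|u\|_s\|v\|_s$, for any bilinear product of norm at most $1$.
\item $\|u\circ(\id+v)\|_s\le\|u\|_{s+\|v\|_s}$.
\item $\|Du\|_{s',k-1}\le(s-s')^{-1}\|u\|_{s,k}$, for every integer $k\ge2$.
\item $\|u\|_{s',r}\le\|u\|_{s',R-2}+(s'/s)^{R-1}\|u\|_{s,r}$, if $R\ge3$.
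\item If $\id+v$ is the inverse of $\id+u$ and $\|u\|_s<s-s'$, then $\|v\|_{s'}\le\|u\|_s$.
\end{enumerate}
\end{lemm}

\begin{proof}
$(E_1)$ and $(E_2)$ are the Leibniz and Fa\`a di Bruno formulas, read on majorants. The weight $w_{R+1}\le 1$ causes no trouble, because each term of a derivative of order $R+1$ contains at most one factor of order $R+1$. $(E_3)$ follows from $(j+1)s'^j(s-s')\le s^{j+1}$. For $(E_4)$, split the sum at $j=R-2$.

For $(E_5)$, let $V$ be the majorant of $v$ at $x$, and $U$ that of $u$ at $x+v(x)$. As $v=-u\circ(\id+v)$, we have $V(\sigma)\le U(\sigma+V(\sigma))$ and $V(0)<s-s'$. If $V(\sigma)=s-s'$ for some $\sigma\le s'$, then $V(\sigma)\le U(s)<s-s'$, which is absurd. So $V(s')<s-s'$, and then $V(s')\le U(s)$.
\end{proof}

\paragraph{Reduction to a chart.} Fix $x\in M$ and take normal coordinates at $x$ for the metric $\lambda^2g$. On the unit ball this metric is Euclidean up to $O(1/\lambda)$ in every $C^k$-norm, uniformly in $x$. Hence, at a fixed radius, the majorants of a field computed with $\nabla$ and with $D$ agree up to a factor $1+O(1/\lambda)$.

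Moreover $\exp_y(u)=y+u+E(y,u)$, where $E(y,0)=0$ and $E$ is $O(1/\lambda)$ in every $C^k$-norm. Thus, if one of $u_\phi$ and $\phi-\id$ has a majorant $\tau\le1$ at some point, their difference has a majorant $O(\tau/\lambda)$ there. These bounds are uniform in $r\in[R,R+1)$, since the weights are non-increasing and the derivative of order $R+1$ appears linearly.

All the maps below move points by $O(\eta)$, and $(E_1)$--$(E_5)$ were proved point by point. So the estimates at the origin involve only points of the unit ball. It is therefore enough to prove the proposition in this chart, with $\phi-\id$ in place of $u_\phi$. The conversion costs $O(\epsilon/\lambda)$ in $(a)$ and $O(\eta\epsilon/\lambda)$ in $(b)$.

Put $\sigma=(s+s')/2$ and $\kappa=(s'/\sigma)^{R-1}$.

\begin{proof}[Proof of $(a)$]
Write $\phi_i=\id+u_i$ and $\phi_i\circ\cdots\circ\phi_1=\id+v_i$, with $v_0=0$. Then $v_i=v_{i-1}+u_i\circ(\id+v_{i-1})$. By $(E_2)$ and induction, $\|v_i\|_\sigma\le\sum_{j\le i}\|u_j\|_s\le K\epsilon$. The error to be estimated is the sum of the maps
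\[e_i:=u_i\circ(\id+v_{i-1})-u_i=\int_0^1Du_i\circ(\id+tv_{i-1})\cdot v_{i-1}\,dt\;.\]
The first expression gives $\|e_i\|_{\sigma,r}\le2\|u_i\|_s$. The second gives $\|e_i\|_{s',R-2}\le C\epsilon\|u_i\|_s$. By $(E_4)$, we get $\sum_i\|e_i\|_{s',r}\le C\epsilon(\epsilon+\kappa)=\epsilon\,o(1)$.
\end{proof}

\begin{proof}[Proof of $(b)$]
Write $\psi=\id+a$, $\phi=\id+u$ and $c=\id+v$. We have $\|a\|_s\le C\eta$ and $\|u\|_s\le C\epsilon$. We use $(E_1)$--$(E_3)$ and $(E_5)$ a bounded number of times. Each use lowers the radius by a fixed small amount, so that it stays above $\sigma$.

We first work at order $R-2$. Recall that $[a,u]=Du\cdot a-Da\cdot u$ and $\epsilon\le\eta$. Taylor's formula with integral remainder gives
\[e:=\phi\psi-\psi\phi=(u\circ\psi-u)-(a\circ\phi-a)=[a,u]+e'\;,\]
where $e$ has norm at most $C\eta\epsilon$ and $e'$ has norm at most $C\eta^2\epsilon$. Write $(\psi\phi)^{-1}=\id+h$, so that $h$ has norm at most $C\eta$ at order $R$. As $c=(\id+h)\circ(\psi\phi+e)$, we have
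\[v=e+\int_0^1Dh\circ(\psi\phi+te)\cdot e\,dt\;.\]
Hence $\|v-[a,u]\|_{\sigma,R-2}\le C\eta^2\epsilon$. By bilinearity of the bracket,
\begin{equation}\label{fine}
\|v-\eta\epsilon[A,B]\|_{\sigma,R-2}\le C\eta\epsilon(\vartheta+\eta)\;.
\end{equation}

At the full order $r$, a crude bound is enough. By $(E_2)$ and $(E_5)$, we always have $\|v\|_{\sigma,r}\le C\eta$. In the first case of the statement, this is at most $C\eta^{1-K}\epsilon$. In the second case, $(E_5)$ and $(E_3)$ bound $D\psi^{-1}$ at order $r$. We have
\[\psi^{-1}\phi\psi-\id=\int_0^1D\psi^{-1}\circ(\psi+t\,u\circ\psi)\cdot(u\circ\psi)\,dt\;,\]
so this map has norm at most $C\epsilon$, and $\|v\|_{\sigma,r}\le C\epsilon$. In both cases,
\[\|v-\eta\epsilon[A,B]\|_{\sigma,r}\le C\eta^{-K}\cdot\eta\epsilon\;.\]
With \eqref{fine} and $(E_4)$, the error at radius $s'$ is at most $C\eta\epsilon(\vartheta+\eta+\kappa\eta^{-K})$. Finally $\kappa\eta^{-K}=o(1)$, since $R$ is chosen after $\eta$.
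\end{proof}

\section{Frequency creation (proof of Prop. \ref{freq})}\label{secfreq}

Let $\cB_n$ be the space of bounded vector fields on $\R^d$ whose \emph{spectrum}, that is the support of the Fourier transform, lies in $[-n,n]^d$. Bernstein's inequality gives
\begin{equation}\label{bern}
\sup|D^jY|\le(nd)^j\sup|Y|\;,\qquad Y\in\cB_n,\ j\ge0\;.
\end{equation}

\begin{lemm}\label{fourier}
For every integer $n$ there is $N$ such that any $Y\in\cB_n$ with $\sup|Y|\le1$ is a sum of at most $N$ terms
\[c\,[A_m,[\cdots,[A_1,B]\cdots]]\;,\qquad 1\le m\le N,\quad 0\le c\le N\;,\]
where $A_1,\dots,A_m,B\in\cB_9$ are bounded by $1$.
\end{lemm}

\begin{proof}
Let $(e_a)$ be the canonical basis of $\R^d$. For a complex field $V$,
\[[e^{ikx_a}e_a,V]=e^{ikx_a}(\partial_aV-ikV_ae_a)\;.\]
The operator in parentheses has a diagonal symbol, with entries $i\xi_a$ or $i(\xi_a-k)$. Let $Z$ be bounded, with spectrum in a compact set $\Sigma$ on which $\xi_a\notin\{k,2k\}$. Near $\Sigma-ke_a$, the inverse of the symbol agrees with a smooth compactly supported matrix function, whose convolution kernel is integrable. Thus
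\[Z=[e^{ikx_a}e_a,V]\;,\]
where $V$ has its spectrum in $\Sigma-ke_a$ and $\sup|V|\le C(\Sigma,k)\sup|Z|$. Taking real parts,
\begin{equation}\label{real}
\mathrm{Re}\,Z=[\cos(kx_a)e_a,\mathrm{Re}\,V]-[\sin(kx_a)e_a,\mathrm{Im}\,V]\;.
\end{equation}

Suppose that the spectrum of $Y$ lies in $\prod_a[-n_a,n_a]$, where the $n_a$ are integers and some $n_a$ is at least $5$. A smooth partition of unity in $\xi_a$ gives $Y=Y_0+\mathrm{Re}\,Z$, with uniformly bounded terms. Here $|\xi_a|\le4$ on the spectrum of $Y_0$, and $3\le\xi_a\le n_a$ on that of $Z$. Apply \eqref{real} with $k=1$. The fields $Y_0$, $\mathrm{Re}\,V$ and $\mathrm{Im}\,V$ have their spectra in the box where $n_a$ is lowered by $1$.

By induction, $Y$ is a sum of iterated brackets, possibly with $m=0$, whose innermost entries are in $\cB_4$. Apply \eqref{real} once more to these entries, with $a=1$ and $k=5$. Now $m\ge1$ and all the entries are in $\cB_9$. It remains to normalize the innermost entry and to choose its sign.
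\end{proof}

Fix a finite atlas $x^\alpha\colon U_\alpha\to\R^d$ such that $Dx^\alpha$ and its inverse have norm at most $2$. Fix a partition of unity $(\chi_\alpha)$ with compact supports in the $U_\alpha$. Let $\tilde\chi_\alpha\in C_c^\infty(U_\alpha,[0,1])$ be equal to $1$ near the support of $\chi_\alpha$.

For a field $Y$ on $\R^d$, let $Y^\lambda$ be its pull-back to $U_\alpha$ by $\lambda x^\alpha$. For a field $X$ on $M$, let $X_\alpha$ be the push-forward of $\tilde\chi_\alpha X$ by $\lambda x^\alpha$, extended by zero. Hence $X=\sum_\alpha\chi_\alpha X_\alpha^\lambda$.

For the metric $\lambda^2g$, the cutoffs have derivatives $O(1/\lambda)$ and the chart $\lambda x^\alpha$ has higher derivatives $O(1/\lambda)$. So each of the operations $X\mapsto X_\alpha$, $Y\mapsto\chi_\alpha Y^\lambda$ and $Y\mapsto\tilde\chi_\alpha Y^\lambda$ multiplies the size of the $j$-th derivative by at most $2^{j+1}$, up to $O(1/\lambda)$ times the derivatives of order at most $j$. For $\lambda$ large and $\chi\in\{\chi_\alpha,\tilde\chi_\alpha\}$, this gives
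\begin{equation}\label{chart}
\|X_\alpha\|_{s/2}\le3|X|_s\quad\text{and}\quad|\chi Y^\lambda|_{s/2}\le3\|Y\|_s\;,\qquad 1/8\le s\le2\;.
\end{equation}
By \eqref{bern} and the choice $b=18d$, it also gives
\begin{equation}\label{target}
\tfrac14\chi Y^\lambda\in\cT(\lambda,r+1)\subset\cT(\lambda,r)\qquad\text{if }Y\in\cB_9\text{ and }\sup|Y|\le1\;.
\end{equation}

\begin{lemm}\label{synth}
For every integer $n$ there is $C_n$ such that the following holds in the limit regime, under $(H)$. Let $W=\sum_\alpha\chi_\alpha Y_\alpha^\lambda$, where $Y_\alpha\in\cB_n$ and $\sup|Y_\alpha|\le\tau\le n$. Then there is $\gamma\in\Gamma$ with
\[|u_\gamma-\epsilon W|_{1/2}\le\epsilon\,(C_n\theta\tau+o(1))\;.\]
\end{lemm}

\begin{proof}
In this proof the constants depend on $n$, and not on $\theta$. By Lemma \ref{fourier}, $W$ is the sum of a bounded number of terms $\tau c\,\chi_\alpha[A_m,[\cdots,[A_1,B]\cdots]]^\lambda$. Consider one of them and put
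\[\hat A_j=\tfrac14\tilde\chi_\alpha A_j^\lambda\;,\qquad\hat B_0=\tfrac14\chi_\alpha B^\lambda\;,\qquad\hat B_j=[\hat A_j,\hat B_{j-1}]\;.\]
As $\tilde\chi_\alpha=1$ near the support of $\chi_\alpha$, we have, for the norm $|\cdot|_1$,
\begin{equation}\label{Bj}
\hat B_j=4^{-j-1}\chi_\alpha[A_j,[\cdots,[A_1,B]\cdots]]^\lambda+O(1/\lambda)\;.
\end{equation}
By \eqref{bern} and \eqref{chart}, the norms $|\hat A_j|_1$ and $|\hat B_j|_1$ are bounded independently of $r$, once $\lambda$ is large.

By \eqref{target} and $(H)$, there are $\psi_j,\phi_0\in\Gamma$ with
\[|u_{\psi_j}-\eta\hat A_j|_1\le\theta\eta\quad\text{and}\quad|u_{\phi_0}-\epsilon\hat B_0|_1\le\theta\epsilon\;.\]
In the second case of $(H)$, we choose $\psi_j$ so that its estimate holds at order $r+1$. Put $\phi_j=\phi_{j-1}^{-1}\psi_j^{-1}\phi_{j-1}\psi_j$ and $s_j=1-j/(4m)$. We claim that
\begin{equation}\label{phij}
|u_{\phi_j}-\epsilon\eta^j\hat B_j|_{s_j}\le\epsilon\eta^j(C\theta+o(1))\;,\qquad 0\le j\le m\;.
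\end{equation}
This follows by induction from Proposition \ref{calc}$(b)$, applied with the amplitude $\epsilon\eta^{j-1}$ and a large $K\ge m$. If $\epsilon=\eta$, this amplitude is at least $\eta^K$.Let $p=\lfloor4^{m+1}\tau c\,\eta^{-m}\rfloor$. By \eqref{Bj} and \eqref{phij}, the field $p\,u_{\phi_m}$ differs from $\epsilon$ times the term under consideration by at most $\epsilon(C\theta\tau+o(1))$, at radius $3/4$. Moreover $p\,|u_{\phi_m}|_{3/4}\le C\epsilon$. Let $\gamma$ be the product of the elements $\phi_m^p$ over all the terms. Proposition \ref{calc}$(a)$ concludes the proof.
\end{proof}

It remains to cut off the high frequencies. Let $\rho$ be a real Schwartz function of integral $1$ with spectrum in $[-1,1]^d$. Put $C_0=\int|\rho(y)|(1+|y|)\,dy$, and let $P_n$ be the convolution with $n^d\rho(n\,\cdot)$. It sends bounded fields into $\cB_n$. For the sup norm and for all the norms $\|\cdot\|_{s,r}$, which are translation invariant, we have
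\begin{equation}\label{Pn}
\|P_nf\|\le C_0\|f\|\quad\text{and}\quad\|f-P_nf\|\le\frac{C_0}n\|Df\|\;.
\end{equation}

\begin{proof}[Proof of Proposition \ref{freq}$(i)$]
Put $h=2Lb$. As $X\in\cT(L\lambda,r)$, for $\lambda$ large we have $|D^jX_\alpha|\le3h^j$ for $j\le R+1$. Fix an integer $n\ge2C_0h$. Put $l=\lfloor R/2\rfloor$ and
\[Y_\alpha=X_\alpha-(1-P_n)^lX_\alpha\in\cB_n\;.\]
By \eqref{Pn}, for $j\le R-l$,
\[|D^j(X_\alpha-Y_\alpha)|\le(C_0/n)^l\cdot3h^{j+l}\le3\cdot2^{-l}h^j\;.\]
In particular $\sup|Y_\alpha|\le6$. Then \eqref{bern} gives $|D^j(X_\alpha-Y_\alpha)|\le9(nd)^j$ for every $j\le R+1$. Hence
\[\|X_\alpha-Y_\alpha\|_1\le3\cdot2^{-l}e^h+9\sum_{j>R/2}\frac{(nd)^j}{j!}=o(1)\;.\]
By \eqref{chart}, the field $W=\sum\chi_\alpha Y_\alpha^\lambda$ satisfies $|X-W|_{1/2}=o(1)$. We apply Lemma \ref{synth} to $tW$, with $\tau=6t$, and we put $C_1=\max(1,6C_n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{freq}$(ii)$]
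Write $Z=\delta\epsilon X$ with $|X|_{1/2}\le1$. By \eqref{chart}, $\|X_\alpha\|_{1/4}\le3$. Put $Y_\alpha=P_nX_\alpha$, so that $\sup|Y_\alpha|\le3C_0$. By \eqref{Pn}, $(E_3)$ and $(E_4)$,
\[\|X_\alpha-Y_\alpha\|_{1/8}\le\frac{24C_0}n+3(1+C_0)\,2^{1-R}\;.\]
So $W=\sum\chi_\alpha Y_\alpha^\lambda$ satisfies $|X-W|_{1/16}\le C/n+o(1)$, with $C$ independent of $n$. Choose $n\ge\max(2C/\beta,3C_0)$, and then $\theta_\beta\le1$ such that $3C_0C_n\theta_\beta\le\beta/2$. We conclude by applying Lemma \ref{synth} to $\delta W$, with $\tau=3C_0\delta$.
\end{proof}

\section{Proof that Propositions \ref{calc}--\ref{boot} imply main Theorem \ref{main}}\label{secmain}

\paragraph{The open sets.} Let $\eta_*,R_*,\lambda_*$ be given by Proposition \ref{boot}. Let $X_1,\dots,X_q$ be a $\theta_0/2$-net of $\cT(\lambda_*,R_*)$ for the norm $|\cdot|_{\lambda_*,1,R_*}$. Put
\[O_i:=\{\phi\in G:\ |u_\phi-\eta_*X_i|_{\lambda_*,1,R_*}<\theta_0\eta_*/2\}\;.\]
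This set is $C^{R_*}$-open. As $\eta_*$ is small, it contains the diffeomorphism $x\mapsto\exp_x(\eta_*X_i(x))$. A subgroup $\Gamma$ which meets every $O_i$ satisfies $\cC(\lambda_*,\eta_*,\theta_0,R_*)$. Fix such a $\Gamma$ and an integer $k\ge1$. It suffices to show that $\Gamma$ is $C^k$-dense.

\paragraph{Coverings with fast decreasing amplitudes.} Put
\[t=L^{-k}\;,\qquad\beta=\frac t{2L}\;,\qquad\theta=\min(\theta_0,\theta_\beta)\;.\]
Choose $\eta=2^{-i}\eta_*$ small, then an integer $R\ge k$ large, and then $\lambda_1=L^{j_0}\lambda_*$ large. We take them in the limit regime of all the statements used below. Put $\lambda_j=L^{j-1}\lambda_1$ and $\epsilon_j=t^{j-1}\eta$ for $j\ge1$.

By Proposition \ref{boot}, we can assume that $\Gamma$ satisfies $\cC(\lambda_1,\eta,\theta,R)$, and $\cC(\lambda_j,\eta,\theta,R+1)$ for every $j$. By Proposition \ref{repl} and induction, $\Gamma$ satisfies $\cC(\lambda_j,\epsilon_j,\theta,R)$ for every $j$. So $(H)$ holds at each scale $\lambda_j$, with $\epsilon=\epsilon_j$ and $r=R$.

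\paragraph{The itinerary.} Let $\phi_1\in G$ satisfy $|u_{\phi_1}|_{\lambda_1,1,R}\le\eta$. We construct $\gamma_j\in\Gamma$ so that the maps $\phi_{j+1}:=\gamma_j\phi_j$ satisfy
\begin{equation}\label{itin}
|u_{\phi_j}|_{\lambda_j,1,R}\le\epsilon_j\qquad\text{for every }j\ge1\;.
\end{equation}
Assume \eqref{itin} for $j$. Let $\gamma_j$ be given by Proposition \ref{freq}$(ii)$ at scale $\lambda_j$, with $Z=-u_{\phi_j}$ and $\delta=1$. By Proposition \ref{calc}$(a)$,
\[|u_{\phi_{j+1}}|_{\lambda_j,1/L,R}\le\epsilon_j(\beta+o(1))\le t\epsilon_j/L\;.\]
By \eqref{scale}, this is \eqref{itin} for $j+1$.

For $l\le k$, inequality \eqref{itin} gives $|\nabla^lu_{\phi_j}|\le l!\,\lambda_j^{k-1}\epsilon_j$, which tends to $0$ as $j\to\infty$. Hence $\gamma_j\cdots\gamma_1=\phi_{j+1}\phi_1^{-1}$ converges to $\phi_1^{-1}$ in the $C^k$-topology. So the $C^k$-closure of $\Gamma$ in $G$ is a subgroup which contains a neighborhood of the identity. As $G$ is connected, this closure is $G$.\qed

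\section{Replication of the covering (proof of Prop. \ref{repl} and \ref{boot})}\label{secrepl}

\begin{proof}[Proof of Proposition \ref{repl}]
Put $\beta=1/(16LC_1)$ and $\theta_0=\min(\theta_\beta,1/(2C_1))$. Let $X\in\cT(L\lambda,r)$. All the norms are taken at scale $\lambda$ unless otherwise stated.

By Proposition \ref{freq}$(i)$, in the limit regime there is $\gamma_1\in\Gamma$ such that $Z:=t\epsilon X-u_{\gamma_1}$ satisfies $|Z|_{1/2}\le\delta\epsilon$, where $\delta:=2C_1\theta t\le1$. By Proposition \ref{freq}$(ii)$, there is $\gamma_2\in\Gamma$ with
\[|u_{\gamma_2}-Z|_{1/16}\le\epsilon\Big(\frac{\theta t}{8L}+o(1)\Big)\;.\]
As $|X|_{1/16}\le e^{2b}$, both displacements have norm at most $C\epsilon$ at radius $1/16$. By Proposition \ref{calc}$(a)$,
\[|u_{\gamma_1\gamma_2}-t\epsilon X|_{1/32}\le\epsilon\Big(\frac{\theta t}{8L}+o(1)\Big)\le\frac{\theta t\epsilon}{4L}\;.\]
By \eqref{scale}, this reads $|u_{\gamma_1\gamma_2}-t\epsilon X|_{L\lambda,1,r}\le\theta t\epsilon/4$.
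\end{proof}

\begin{proof}[Proof of Proposition \ref{boot}]
We use Proposition \ref{repl} only with $\epsilon=\eta$ and $t\in\{1,1/2\}$. Let $\eta_0(\theta)$, $R_0(\theta,\eta)$ and $\lambda_0(\theta,\eta,R)$ be thresholds valid for these two values of $t$. Take
\[\eta_*\le\eta_0(\theta_0)\;,\qquad R_*\ge R_0(\theta_0,\eta_*)\;,\qquad\lambda_*\ge\lambda_0(\theta_0,\eta_*,R_*)\;.\]
All the scales below are of the form $L^j\lambda_*$. We say that a covering property holds \emph{eventually} if it holds at all such scales which are large enough.

For $\theta\le\theta_0$ and $\eta\le\eta_0(\theta)$, call the pair $(\eta,\theta)$ \emph{reached} if $\cC(\lambda,\eta,\theta,R)$ holds eventually for some integer $R\ge R_0(\theta,\eta)$. By Proposition \ref{repl} with $t=1$ and induction, $(\eta_*,\theta_0)$ is reached.

\medskip\noindent\emph{Raising the order.} Assume that $(\eta,\theta)$ is reached, with the integer $R$. We claim that $\cC(\lambda,\eta,\theta/4,R')$ holds eventually for every integer $R'\ge R$. For $R'=R$ this is Proposition \ref{repl}. By induction, it is enough to treat $R'=R+1$.

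Fix a large scale $\lambda$ at which $\cC(\lambda,\eta,\theta/4,R)$ holds. By total boundedness of the targets, a \emph{finite} subset $F\subset\Gamma$ realizes $\cC(\lambda,\eta,\theta/2,R)$. The derivatives of order $R+1$ of the targets and of the displacements of the elements of $F$ are bounded. Hence $\cC(\lambda,\eta,\theta,R+\mu)$ holds for some small $\mu>0$.

Proposition \ref{repl} gives $\cC(L\lambda,\eta,\theta/4,R+\mu)$. Put $\mu'=\min(4\mu,1)$. The norm of order $R+\mu'$ is at most $4$ times the norm of order $R+\mu$, and the set of targets does not grow with the order. Thus $\cC(L\lambda,\eta,\theta,R+\mu')$ holds. The threshold $\lambda_0$ does not depend on $\mu$, so we can repeat this step. After finitely many steps we obtain $\cC(\lambda',\eta,\theta,R+1)$ at some scale $\lambda'\ge\lambda$. As $\lambda$ was taken large, Proposition \ref{repl} applies at order $R+1$ from $\lambda'$ on. This proves the claim.

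\medskip\noindent\emph{Lowering the amplitude and the error.} Assume that $(\eta,\theta)$ is reached. Take $R'\ge R_0(\theta,\eta/2)$ large. By the claim and Proposition \ref{repl} with $t=1/2$, the property $\cC(\lambda,\eta/2,\theta,R')$ holds eventually. So $(\eta/2,\theta)$ is reached. If moreover $\eta\le\eta_0(\theta/4)$, the claim shows that $(\eta,\theta/4)$ is reached.

Therefore, for every $l\ge0$, the pair $(2^{-i}\eta_*,4^{-l}\theta_0)$ is reached for all large $i$. Together with the claim, this is the proposition.
\end{proof}

\section{Proof of Corollary \ref{corB}}\label{secB}

A tuple which generates a dense subgroup has a word in each $O_i$. Words depend continuously on the tuple for the $C^{R_*}$-topology. So openness follows from Theorem \ref{main}. It remains to find dense pairs close to the identity, since further generators do no harm.

For a closed subgroup $H\subset G$, let $\mathfrak h$ be the set of vector fields whose flow lies in $H$. We use the following standard facts. The set $\mathfrak h$ is closed and $H$-invariant, and it is a vector space by Trotter's formula. Hence it is a Lie algebra. If it contains every vector field, then $H=G$, because any isotopy is approximated by a concatenation of autonomous flows.

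\begin{lemm}\label{two}
There exist two vector fields on $M$ whose flows generate a dense subgroup of $G$.
\end{lemm}

\begin{proof}
Let $X$ be the gradient of a Morse function, for a metric such that $X=\sum\pm x_i\partial_i$ in a chart around each zero. Let $(\varphi^t)$ be its flow. In a regular level set, take a small open disc $D$ whose closure lies in the basin of a sink $z_0$ (a point if $d=1$). The flow identifies $\R\times D$ with an open subset of $M$, on which $X=\partial_t$. Put $B=(0,1)\times D$.

Choose a field $Y_0$ which is equal to $\pm\partial_1$ in the chart near each zero of $X$, and whose flow takes each zero of $X$ into $B$. If $d\ge2$, take it tangent to disjoint arcs joining the zeros to $B$. If $d=1$, take it nowhere zero.

The operator $Q=\mathrm{ad}_X^2-1$ kills $Y_0$ near the zeros of $X$. So the support $K$ of $QY_0$ contains no zero of $X$. The Morse function increases by a definite amount in unit time from any point of $K$. Thus there is $N$ such that no orbit meets $K$ at $N$ times mutually at distance at least $1$. Put $p=N+1$.

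Every field with compact support in $B$ is a sum of brackets of such fields. Indeed, if $\chi=1$ near the support of $f$, then
\[2f\partial_k=[\chi\partial_k,x_kf\partial_k]-[\chi x_k\partial_k,f\partial_k]\;.\]
So we can choose countably many $p$-tuples $(A_{j,1},\dots,A_{j,p})$ of such fields, whose brackets $[A_{j,1},[\cdots,A_{j,p}]\cdots]$ span a dense subspace of the fields with compact support in $B$.

On $\R\times D$ we have $Q=\partial_t^2-1$. For $i<p$, solve $Q\tilde A=A_{j,i}$ with $\tilde A=0$ for $t\le0$, and cut off in $1<t<2$. For $i=p$, solve it with $\tilde A=0$ for $t\ge1$, and cut off in $-1<t<0$. We obtain fields $\tilde A_{j,i}$ with compact support in $(-1,2)\times D$, such that
\begin{equation}\label{QA}
[Q\tilde A_{j,1},[\cdots,Q\tilde A_{j,p}]\cdots]=[A_{j,1},[\cdots,A_{j,p}]\cdots]\;.
\end{equation}
Let $\tau_{j,i}$ be distinct powers of $10$, so large that the \emph{slots} $(\tau_{j,i}-1,\tau_{j,i}+2)\times D$ do not meet $K$. The slots accumulate only at $z_0$. Put
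\[Y=Y_0+\sum_{j,i}c_{j,i}\,\varphi^{\tau_{j,i}}_*\tilde A_{j,i}\;.\]
Here the $c_{j,i}>0$ are so small that the series converges in $C^\infty$ and the flow of $Y$ still takes each zero of $X$ into $B$.

Let $H$ be the closed group generated by the flows of $X$ and $Y$. Then $\mathfrak h$ contains $QY$, and hence the fields
\[Z_j:=[\varphi_*^{-\tau_{j,1}}QY,[\cdots,\varphi_*^{-\tau_{j,p}}QY]\cdots]\;.\]
Let $x\ne z_0$ be a point with $Z_j(x)\ne0$. The $p$ points $\varphi^{\tau_{j,i}}(x)$ lie in the support of $QY$. At most $N-1$ of them lie in $K$, so at least two lie in slots. A non-zero difference of two powers of $10$ determines both powers. Hence each of these two points lies in the slot with the same index, and $x\in(-1,2)\times D$.

On this set, $\varphi_*^{-\tau_{j,i}}QY=c_{j,i}Q\tilde A_{j,i}$. So $Z_j$ is a non-zero multiple of \eqref{QA}. Therefore $\mathfrak h$ contains all the fields with compact support in $B$, and also those with compact support in $h(B)$, for any $h\in H$.

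The complement of $\bigcup_{h\in H}h(B)$ is compact, is invariant by $(\varphi^t)$, and contains no zero of $X$. So it is empty. By a partition of unity, $\mathfrak h$ contains every vector field.
\end{proof}

By Lemma \ref{two}, each $O_i$ contains a finite product of maps of these two flows. Let $\delta>0$ be small, and replace each time in these products by the nearest multiple of $\delta$. We see that the two time-$\delta$ maps generate a group which meets every $O_i$. By Theorem \ref{main}, this group is dense. Letting $\delta\to0$ ends the proof of Corollary \ref{corB}.\qed

\section{Prescribing elements (proof of Theorem \ref{thC})}

We use the following result, which builds on \cite{CF06,Av08,Mi13}.

\begin{thm}[Le Roux--Mann \cite{LM18}]
For a closed connected manifold $M$, every countable subset of $G=\Diff_0^\infty(M)$ is contained in a finitely generated subgroup of $G$.
\end{thm}

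The number of generators can be bounded by an integer $\ell$ which depends only on $M$. Otherwise, for each $n$ we could pick a countable set contained in no $n$-generated subgroup, and the union of these sets would contradict the theorem.

\begin{proof}[Proof of Theorem \ref{thC}$(2)$]
Let $\mathcal V\subset G^2$ be the open set of Corollary \ref{corB}, and put $\mathcal U=\mathcal V\times G^\ell$. Let $C$ be contained in the group generated by $a_1,\dots,a_\ell$. Given $(f_1,f_2,h_1,\dots,h_\ell)\in\mathcal U$, choose words $w_i$ in $f_1,f_2$ which are close to $a_ih_i^{-1}$. Replace $h_i$ by the nearby map $h_i'=w_i^{-1}a_i$. The new group contains $w_ih_i'=a_i$ for every $i$, and so it contains $C$.
\end{proof}

From now on $M=\R/\Z$, so that $G$ is the group of orientation preserving diffeomorphisms. We need:

\begin{thm}[Herman--Yoccoz \cite{He79,Yo84}]\label{HY}
An element of $G$ with a Diophantine rotation number is $C^\infty$-conjugate to a rotation.
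\end{thm}

For $1\le i\le4$, let $I_i$ be the closed arc $[i/4,(i+3)/4]$. Every closed arc of length $1/2$ lies in some $I_i$. Let $\mathcal W\subset G^8$ be the non-empty $C^1$-open set of tuples $(f_i)_{1\le i\le8}$ such that
\[Df_i>1\quad\text{and}\quad Df_{i+4}<1\quad\text{on }I_i\;,\qquad 1\le i\le4\;.\]
The next lemma is a variant, for a $C^1$-open set, of \cite[Cor.~A]{Be21}.

\begin{lemm}\label{dio}
For a $C^\infty$-dense set of tuples in $\mathcal W$, some positive word has a Diophantine rotation number.
\end{lemm}

\begin{proof}
Let $F_i$ be lifts of the $f_i$ to $\R$, and fix a small $t>0$. We claim that for all $x\le y$ there is $i$ with $F_i(y)-F_i(x)\ge y-x$. Write $y-x=n+\delta$, with $n\in\Z$ and $0\le\delta<1$. If $\delta\le1/2$, choose a map which expands the arc $[x,x+\delta]$. Otherwise choose one which contracts the arc $[x+\delta,x+1]$. This proves the claim.

For a positive word $w$, let $w_s$ be its value on the maps $F_i+s$. Choosing the letters one by one with the claim, we get a word $w$ of length $n>2/t$ such that $w_t(0)-w_0(0)\ge nt>2$. The translation number of $w_s$ differs from $w_s(0)$ by at most $1$. So it takes different values at $s=0$ and $s=t$. As it is continuous in $s$, it is Diophantine for some $s\in[0,t]$.
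\end{proof}

\begin{lemm}\label{semi}
A $C^\infty$-dense set of tuples in $\mathcal W\times\mathcal W$ span a semi-group which is dense in $G$.
\end{lemm}

\begin{proof}
Apply Lemma \ref{dio} to both factors. By Theorem \ref{HY}, the closure of the semi-group then contains two circle actions, one from each factor. They are the flows of positive fields $X_1$ and $X_2$ of period $1$. Choose a coordinate in which $X_1=\partial_x$, and write $X_2=v\,\partial_x$, so that $\int dx/v=1$.

There is $v'$ arbitrarily close to $v$, with $\int dx/v'=1$, whose Fourier coefficients of orders $1$ and $2$ are non-zero. The field $v'\partial_x$ is the image of $X_2$ by a diffeomorphism close to the identity. After conjugating the second factor by it, we can assume that $v=v'$.

The closure of the semi-group contains the closed group $H$ generated by the two flows. The algebra $\mathfrak h$ is closed and invariant by rotations. So its complexification contains every Fourier component of $X_2$. In particular it contains $E_k=e^{2\pi ikx}\partial_x$ for $|k|\le2$. As $[E_k,E_l]=2\pi i(l-k)E_{k+l}$, it contains every $E_k$. Thus $\mathfrak h$ contains every vector field, and $H=G$.
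\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}$(1)$]
Let $\iota(x)=-x$, and put $\mathcal U=\mathcal W\times\mathcal W\times G^{2\ell}\times G\iota$. This set is $C^1$-open. Given a countable set $C$, choose $a_1,\dots,a_\ell\in G$ which generate a group containing $(C\cup C\iota)\cap G$. Put $a_{\ell+i}=a_i^{-1}$ for $1\le i\le\ell$, and $a_{2\ell+1}=\iota$. The semi-group spanned by $a_1,\dots,a_{2\ell+1}$ contains $C$.

Take a tuple in $\mathcal U$, and denote its last entries by $h_1,\dots,h_{2\ell+1}$. By Lemma \ref{semi}, after a small perturbation its first $16$ entries span a semi-group $S$ which is dense in $G$. Choose $w_i\in S$ close to $a_ih_i^{-1}\in G$, and replace $h_i$ by the nearby map $h_i'=w_i^{-1}a_i$. The new semi-group contains $w_ih_i'=a_i$ for every $i$, and so it contains $C$.
\end{proof}

For every $1\le r\le\infty$, the set $\mathcal U$ is $C^r$-open and lies in the $C^r$-closure of the tuples whose semi-group contains $C$. This proves Conjecture \ref{conjB}.

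\end{document}
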